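\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\Zb}{\overline{\Z}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Prob}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Integral points on random plane curves with sign coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
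\begin{document}
\begin{abstract}
Let $f(x,y)$ be a polynomial of total degree $d$ whose coefficients are independent uniform signs. We prove that, with probability $1-O(d^{-1/2})$, the equation $f=0$ has no solution in the ring of integers of any number field of degree at most $d/(\log d)^{25}$. Neither the size of the solution nor the discriminant of the field is restricted. The error term is sharp, and the degree bound is sharp apart from the logarithm. For large odd $d$, more than $93\%$ of these equations violate the integral Hasse principle. All results are unconditional.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A Diophantine equation whose degree is large compared with its number of variables is expected to have no solutions, even when congruences permit them. Poonen and Voloch \cite{PV} made this precise for hypersurfaces of fixed degree with growing coefficients. Browning and Sawin \cite{BS} studied solubility in the opposite regime, where the coefficients are $\pm1$ and the degree $d$ grows. They proved that almost all such hypersurfaces in $\PP^n$ have a rational point when $n\geq d+\log d$. They also conjectured that almost all are smooth, and Ono and Swaminathan \cite{OS} proved this for each fixed $n$.

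The solutions found in \cite{BS} have coordinates $0$ and $\pm1$. Insolubility is a different kind of problem, since points of every height must be excluded while only finitely many random signs are available. Here we solve this problem for integral points in two variables, over all number fields of degree up to nearly $d$ at once.

Let $\Prob$ denote probability. We consider
\begin{equation}\label{eq:model}
 f(x,y)\coloneqq\sum_{i+j\leq d}\eps_{ij}x^iy^j,
\end{equation}
where the $\eps_{ij}$ are independent and uniform in $\{-1,1\}$. This is the affine equation of a plane curve in the model of Browning and Sawin. Write $\mathcal B_d$ for the set of these polynomials and $\Zb$ for the ring of algebraic integers. For $P=(x,y)\in\Qb^2$, put $\deg P\coloneqq[\Q(x,y):\Q]$, and let $h(P)$ be the absolute logarithmic Weil height of $(1:x:y)$.

\begin{theorem}\label{thm:main}
As $d\to\infty$, we have
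\[
 \Prob\left(f(P)=0\text{ for some }P\in\Zb^2
 \text{ with }\deg P\leq\frac{d}{(\log d)^{25}}\right)=O(d^{-1/2}).
\]
In particular, almost every $f\in\mathcal B_d$ has no zero in $\Z^2$.
\end{theorem}

\begin{remark}
For odd $d$, the event $f(1,0)=0$ has probability of order $d^{-1/2}$, so the error term is sharp. For every $a\in\Z$, the roots of $f(a,y)$ are algebraic integers. Thus every $f\in\mathcal B_d$ has infinitely many zeros in $\Zb^2$ of degree at most $d$. We have not optimized the exponent $25$.
\end{remark}

If $4$ divides $d$, then $f$ has no $2$-adic zero \cite[Section~2]{BS}. For odd $d$, our second result shows that there is usually no local obstruction. Call $f$ \emph{everywhere locally soluble} if it has a zero in $\R^2$ and in $\Z_p^2$ for every prime $p$.

\begin{theorem}\label{thm:local}
As $d\to\infty$ through odd integers, we have
\[
 \liminf\Prob(f\text{ is everywhere locally soluble})
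 \geq\prod_{p\geq3}\left(1-\Bigl(1-\frac1p+\frac1{p^3}\Bigr)^{p^2-1}\right)>0.93.
\]
\end{theorem}

Together, the two theorems have the following immediate consequence.

\begin{corollary}[Failure of the integral Hasse principle]\label{cor:hasse}
For every sufficiently large odd $d$, more than $93\%$ of the polynomials in $\mathcal B_d$ are everywhere locally soluble but have no zero in the ring of integers of any number field of degree at most $d/(\log d)^{25}$.
\end{corollary}

For points of moderate height, integrality is not needed.

\begin{theorem}\label{thm:small}
With probability $1-O(d^{-1/2})$, the polynomial $f$ has no zero $P\in\Qb^2$ such that
\[
 \deg P\leq\frac d{(\log d)^{12}}
 \qquad\text{and}\qquad
 (\deg P)^2h(P)\leq\frac{d^2}{(\log d)^{16}}.
\]
\end{theorem}

\begin{remark}
We do not prove that almost all of these curves have no \emph{rational} point. By Theorem~\ref{thm:small}, that would follow from a bound $h(P)\leq d^{2-\epsilon}$ for rational points on the smooth ones. Height bounds polynomial in $d$ have recently been announced, but the version quoted in \cite[Assumption~1]{Cub} has exponent $4\cdot10^{16}$. We use no effective form of the theorems of Siegel or Faltings.
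\end{remark}

\begin{remark}
In one variable, Konyagin \cite{Kon99} proved that a random polynomial with coefficients $0$ and $1$ and constant term $1$ is unlikely to have a factor of degree below $cd/\log d$. Bary-Soroker, Koukoulopoulos, and Kozma \cite{BKK} reached $cd$ for general coefficient distributions. Irreducibility was proved by Breuillard and Varj\'u \cite{BV} under the Riemann hypothesis for Dedekind zeta functions, and by Kogler \cite{Kog} unconditionally for coefficients $0$ and $1$. Theorem~\ref{thm:main} is a two-variable counterpart of Konyagin's theorem. It shows, for example, that with high probability none of the infinitely many polynomials $f(a,y)$, with $a\in\Z$, has a nonconstant factor of degree at most $d/(\log d)^{25}$.
\end{remark}

\begin{remark}
On an irreducible curve with $d$ points at infinity, there are only finitely many integral points of degree less than $d/2$. This extension of Siegel's theorem follows from Vojta's inequality \cite{Voj92} (see also Levin \cite{Lev}), and it does not say how often the finite set is empty. For growing coefficients, Bhargava \cite{Bha} proved that most hyperelliptic curves of large genus have no rational point, and Akhtari and Bhargava \cite{AB} proved that a positive proportion of Thue equations fail the integral Hasse principle. Those arguments depend on the special shape of the equations.
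\end{remark}

\subsection*{Strategy of proof}
For points of small height we use a union bound. There are too many points for a uniform probability estimate to suffice, so we prove an inverse theorem. It says that few points of small degree are zeros of $f$ with probability exceeding $2^{-r}$. As in \cite{Kon99}, the arithmetic input is Dobrowolski's bound for the Mahler measure.

An integral point of large height has conjugates very near the line at infinity. We record which points at infinity they approach, calling this the type of the point. We also record its height up to a factor of two, calling this its scale. We then reveal the homogeneous parts of $f$ in order of decreasing degree, in four groups. The first group confines all possible zeros of a given type and scale to one auxiliary curve. The second makes $f=0$ transverse to that curve near infinity. The third locates the intersections so precisely that Liouville's inequality leaves only $e^{o(d)}$ candidates. The fourth eliminates each candidate except with exponentially small probability.

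It remains to show that only $e^{o(d)}$ scales occur. Here we apply Roth's method to points lying on \emph{different} curves with the same leading form. These curves share their points at infinity, so the auxiliary polynomial is subject to linear conditions over a single number field. This step combines high-order vanishing at infinity, as in Corvaja and Zannier \cite{CZ}, with Wirsing's treatment of points of bounded degree \cite{Wir} and the idea of moving targets \cite{Voj96}. The passage to Roth's lemma by taking a norm is due to Bombieri \cite{Bom}.

Section~\ref{sec:concentration} collects the estimates for sign sums, and Section~\ref{sec:small} proves the inverse theorem. Section~\ref{sec:infinity} defines types and scales. Section~\ref{sec:scale} treats a single scale, and Section~\ref{sec:roth} bounds the number of scales. Section~\ref{sec:local} concerns points over finite fields. The theorems are deduced in Section~\ref{sec:proofs}.

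\section{Relations and concentration}\label{sec:concentration}

A sign sum can concentrate only if its terms satisfy linear relations with small coefficients. We use this observation to bound the probability of a prescribed value, and then of a value in a prescribed small disc.

Throughout, $d$ is sufficiently large, $L\coloneqq\log d$, and implied constants are absolute. We write $M$ for Mahler measure, so that $\log M(\beta)=(\deg\beta)h(\beta)$. A \emph{sign polynomial} of degree $n$ is a sum $\sum_{i=0}^n\pm X^i$. When it is random, its signs are independent and uniform. A root of unity of degree $\phi$ has order at most $2\phi^2$.

We call $f$ \emph{smooth} if its homogenization defines a smooth complex curve. Such a polynomial is absolutely irreducible. The theorem of Ono and Swaminathan \cite[Theorem~1.1]{OS}, in projective dimensions two and one, gives
\begin{equation}\label{eq:smooth}
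 \Prob(f\text{ is not smooth, or its leading form has a repeated factor})\ll d^{-1/2}.
\end{equation}

A \emph{relation} is a nonzero polynomial with coefficients in $\{-1,0,1\}$. The roots of a relation in one variable are algebraic integers of modulus less than $2$. If two choices of signs on a set of monomials give the same value at $P$, then half their difference is a relation vanishing at $P$. Put $\rho(P)\coloneqq\Prob(f(P)=0)$. If some set of $r$ monomials of degree at most $d$ supports no relation vanishing at $P$, it follows that
\begin{equation}\label{eq:free}
 \rho(P)\leq2^{-r}.
\end{equation}
This remains true after conditioning on coefficients outside that set.

We need two results of Dobrowolski \cite[Theorem~1 and Lemma~3]{Dob}. Suppose that $\beta\ne0$ is not a root of unity and has degree at most $n$, where $n\geq3$. Then
\begin{equation}\label{eq:dob}
 \log M(\beta)\gg(\log n)^{-3}.
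\end{equation}
Moreover, $\deg\beta^s=\deg\beta$ for all but at most $\log_2n$ primes $s$. For the remaining, nonexceptional primes we have
\begin{equation}\label{eq:power}
 \log M(\beta^s)=s\log M(\beta).
\end{equation}
This identity also holds trivially for roots of unity.

\begin{lemma}\label{lem:dilation}
Let $\beta$ be a nonzero algebraic number that is not a root of unity.
\begin{enumerate}
\item If $n$ is sufficiently large, independently of $\beta$, then $\beta$ and $\beta^{n^2}$ are not both roots of relations of degree less than $n$.
\item If $\deg\beta\leq d^7$, then for some positive integer $s\leq2L^5$, the number $\beta^s$ is not a root of any relation with at most $d^2$ terms.
\end{enumerate}
\end{lemma}
\begin{proof}
If (1) fails, then $\beta$ is an algebraic integer of degree less than $n$ whose conjugates have modulus less than $2^{1/n^2}$. Hence $\log M(\beta)\leq1/n$, contrary to \eqref{eq:dob}. For (2), choose a prime $s\in[L^5,2L^5]$ satisfying \eqref{eq:power}. Then $\log M(\beta^s)\gg L^2$, whereas a relation with at most $d^2$ terms has Mahler measure at most $d$.
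\end{proof}

Roots of unity require a separate estimate.

\begin{lemma}\label{lem:torsion}
Each of the following events has probability $O(d^{-1/2})$.
\begin{enumerate}
\item A random sign polynomial of degree $d$ vanishes at a root of unity of degree at most $d/L$.
\item The polynomial $f$ has a zero of degree at most $d/L$, each of whose coordinates is zero or a root of unity.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Lemmas~3.2 and~3.3]{OS}, a sign sum in $\F_p^\phi$ whose terms include $J$ disjoint bases takes each value with probability at most $(p^{-1}+J^{-1/2})^\phi$. Let $\zeta$ be a root of unity of degree $\phi\leq d/L$. The list $1,\zeta,\ldots,\zeta^d$ contains at least $d/(2\phi)$ disjoint bases of $\Z[\zeta]$. Reducing modulo $p$ and letting $p\to\infty$, we find that $\sum_{i\leq d}\pm\zeta^i$ takes each value with probability at most $(2\phi/d)^{\phi/2}$.

For (2), apply this to the pure powers of a nonzero coordinate of largest degree, noting that $f(0,0)\ne0$. There are $O(\phi^4)$ roots of unity of degree at most $\phi$. Both probabilities are therefore
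\[
 \ll\sum_{\phi\leq d/L}\phi^8(2\phi/d)^{\phi/2}\ll d^{-1/2}.\qedhere
\]
\end{proof}

Let $U$ be the set of roots of unity of degree less than $\lceil15L\rceil$, and put
\[
 \gamma\coloneqq e^{-L^5},\qquad\delta\coloneqq e^{-L^7}.
\]

\begin{lemma}\label{lem:ball}
Suppose that $1/3\leq|w|\leq2$ and $\dist(w,U)\geq\gamma$. If $g$ is a random sign polynomial of degree at least $d/2$, then for every $c\in\C$ we have
\[
 \Prob(|g(w)-c|\leq2\delta)\leq d^{-10}.
\]
\end{lemma}
\begin{proof}
Put $n\coloneqq\lceil15L\rceil$. Suppose that $w$ and $w^{n^2}$ are at distance less than $\gamma$ from roots $\beta$ and $\beta'$, respectively, of relations of degree less than $n$. The algebraic integer $\beta^{n^2}-\beta'$ has modulus at most $(n^23^{n^2}+1)\gamma$. It has at most $n^2$ conjugates, each of modulus at most $2^{n^2+1}$. Its norm is thus less than $1$ in absolute value, so it is zero. Lemma~\ref{lem:dilation}(1) gives $\beta\in U$, a contradiction.

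Hence one of the numbers $w'\in\{w,w^{n^2}\}$ satisfies $|q(w')|\geq\gamma^n$ for every relation $q$ of degree less than $n$. The $2^n$ sums $\sum_{i<n}\pm(w')^i$ then differ pairwise by at least $2\gamma^n>4\delta$. Conditioning on the other signs of $g$ gives the bound $2^{-n}\leq d^{-10}$.
\end{proof}

\section{Points of small height}\label{sec:small}

We show that few points have large $\rho(P)$. The argument bounds the height of such a point and then applies the following count. Over $\Q$, a sharper count is due to Dubickas and Konyagin \cite{DK}.

\begin{lemma}\label{lem:count}
Let $E$ be a number field, and let $k\geq1$ and $\lambda\geq0$. The number of $\tau\in\Qb$ with $[E(\tau):\Q]\leq k$ and $[E(\tau):E]h(\tau)\leq\lambda$ is at most $\exp(O(k\lambda+k\log2k))$.
\end{lemma}
\begin{proof}
Fix $m=[E(\tau):E]$, and choose a prime $p$ with $2me^{4\lambda}<p\leq4me^{4\lambda}$. Scale each minimal polynomial over $E$ to have Gauss norm $1$ at every place above $p$. There are at most $p^{(m+1)[E:\Q]}\leq p^{2k}$ possible reductions modulo $p$. It suffices to show that nonconjugate numbers give different reductions.

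Suppose that two such polynomials $g,g'$ are congruent. Their resultant is divisible by $p^m$, so the nonzero discriminant of $gg'$ is divisible by $p^{2m}$ at the places above $p$. At an infinite place, Mahler's inequality bounds this discriminant by $(2m)^{2m}M(gg')^{4m-2}$. At a finite place it is bounded by the $(4m-2)$th power of the Gauss norm. The product formula gives
\[
 2m\log p\leq2m\log(2m)+2(4m-2)\lambda,
\]
which contradicts the choice of $p$.
\end{proof}

Let $\mathcal P$ be the set of $P\in\Qb^2$ with the following three properties: $\deg P\leq d/L^{12}$, some smooth member of $\mathcal B_d$ vanishes at $P$, and some coordinate of $P$ is neither zero nor a root of unity. Lemma~\ref{lem:dilation}(2) and \eqref{eq:free}, applied to powers of that coordinate, give
\begin{equation}\label{eq:rho}
 \rho(P)\leq2^{-d/(2L^5)}\qquad(P\in\mathcal P).
\end{equation}

\begin{proposition}\label{prop:inverse}
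If $d/(2L^5)\leq r\leq d^2/L^{15}$, then at most $2^{r/2}$ points $P\in\mathcal P$ satisfy $\rho(P)>2^{-r}$.
\end{proposition}
\begin{proof}
Call $P=(x,y)$ \emph{degenerate} if $xy=0$, or if $\zeta\coloneqq x^ay^b$ is a root of unity for some coprime integers $a,b$ of modulus at most $d$. In the second case, fix integers with $aa'+bb'=1$ and put $\tau\coloneqq x^{b'}y^{-a'}$. Then $P=(\zeta^{a'}\tau^b,\zeta^{b'}\tau^{-a})$. If $f$ is smooth and vanishes at $P$, then $\tau$ is a root of
\[
 f(\zeta^{a'}Z^b,\zeta^{b'}Z^{-a}).
\]
This Laurent polynomial is nonzero, since the curve $f=0$ is irreducible and not rational. Its coefficients are integers of $E\coloneqq\Q(\zeta)$, and their moduli sum to at most $d^2$ in every embedding. Hence $[E(\tau):E]h(\tau)\leq2L$. If $xy=0$, the nonzero coordinate satisfies the same bound with $E=\Q$. There are $d^{O(1)}$ choices of $a,b,\zeta$. By Lemma~\ref{lem:count}, the number of degenerate points of $\mathcal P$ is at most $\exp(O(d/L^{11}))=\exp(O(r/L))$.

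Now let $P$ be nondegenerate with $\rho(P)>2^{-r}$. Put $n\coloneqq\lceil\sqrt r\rceil$ and $t_0\coloneqq d/(8nL^5)$. Since $t_0\geq L^2$, there is a prime $t\in[t_0,2t_0]$ for which \eqref{eq:power} holds for both $x$ and $y$. Set $Q\coloneqq(x^t,y^t)$. For each positive integer $s\leq2L^5$, the $n^2$ monomials $x^{sti}y^{stj}$ with $0\leq i,j<n$ have degree at most $d$. By \eqref{eq:free}, there is a relation $q_s$, of degree less than $n$ in each variable, such that $q_s(X^s,Y^s)$ vanishes at $Q$. Let $G\in\Z[X,Y]$ be an irreducible factor of $q_1$ vanishing at $Q$.

We claim that $G$ does not divide every $q_s(X^s,Y^s)$. Suppose that it does, and put $N\coloneqq d^5$. If $\beta$ is a nonzero root of $G(X,X^N)$, then $\beta^s$ is a root of the relation $q_s(X,X^N)$ for every $s\leq2L^5$. Thus $\beta$ is a root of unity by Lemma~\ref{lem:dilation}(2). If $G\in\Z[X]$, this makes $P$ degenerate. Otherwise, as $G\ne\pm Y$, the polynomial $G(X,X^N)$ has at least $N-n$ nonzero roots counted with multiplicity. It has at most $n^2$ terms, so each multiplicity is less than $n^2$. The curve $G=0$ therefore contains more than $22n^2$ points whose coordinates are roots of unity.

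Beukers and Smyth \cite{BeS} proved that the number of such points is at most $22$ times the area of the Newton polygon, unless the curve has a component $X^aY^b=\zeta$ with $\zeta$ a root of unity. All components of $G=0$ are conjugate, so all have this form, with $|a|,|b|<n$. Again $P$ is degenerate. This proves the claim.

Choose $s$ such that $G$ does not divide $q_s(X^s,Y^s)$. We have $1\leq M(G)\leq M(q_1)\leq d$. If $G$ involves $Y$, then the resultant of these two polynomials with respect to $Y$ is a nonzero integer polynomial vanishing at $x^t$. Expressing it as a product over the roots of $G(X,\cdot)$ and integrating over $|X|=1$ gives
\[
 \log M(x^t)\leq ns\log M(G)+n\log(n^2)\ll nL^6.
\]
If $G\in\Z[X]$, the same bound is immediate. By symmetry and the choice of $t$, we obtain
\[
 \log M(x)+\log M(y)\ll nL^6/t_0\ll rL^{11}/d.
\]
Lemma~\ref{lem:count}, with $k=d/L^{12}$, leaves $\exp(O(r/L))$ possibilities for $P$.
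\end{proof}

\section{The curve near infinity}\label{sec:infinity}

We turn to integral points of large height. This section describes how their conjugates approach the line at infinity.

We use the two charts $(u,w)=(1/x,y/x)$ and $(u,w)=(1/y,x/y)$. In either chart, the equation of the curve is
\begin{equation}\label{eq:layers}
 F(u,w)\coloneqq u^df=\sum_{i=0}^du^iF_i(w)=0,
\end{equation}
where $F_i$ is a sign polynomial of degree $d-i$. Its coefficients are those of the monomials of $f$ of total degree $d-i$. We call them \emph{layer $i$}. For $|w|\leq1+2/d$, we have $F_i(w)\ll d$ and $F_i'(w)\ll d^2$. Every root $\alpha$ of $F_0$ satisfies $1/2<|\alpha|<2$. A \emph{direction} is a chart together with a root $\alpha$ of the corresponding $F_0$ such that $|\alpha|\leq1+1/d$.

\begin{lemma}\label{lem:good}
With probability $1-O(d^{-1/2})$, the following hold in both charts.
\begin{enumerate}
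\item The polynomial $F_0$ is squarefree.
\item Every direction $\alpha$ satisfies $\dist(\alpha,U)\geq\gamma$ and $|F_1(\alpha)|\geq\delta$.
\item If $|w|\leq1$ and $|F_0(w)|\leq e^{-\lambda}$, where $\lambda\geq L^8$, then $w$ is within $e^{-\lambda/L^8}$ of a root of $F_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is contained in \eqref{eq:smooth}. By Lemma~\ref{lem:torsion}, we may assume that $F_0$ has no zero in $U$. Taking norms gives $|F_0|\geq e^{-O(L^2)}$ on $U$. The bound for $F_0'$ then proves the first assertion of (2). The second follows from Lemma~\ref{lem:ball}, because $F_1$ is independent of $F_0$.

For (3), note that $|F_0(w)|\geq1/3$ when $|w|\leq2/5$. Cover the annulus $2/5\leq|w|\leq1$ by $O(d^2)$ discs of radius $1/d$, whose centers $w_0$ satisfy $1/3\leq|w_0|\leq1$ and $\dist(w_0,U)\geq\gamma$. By Lemma~\ref{lem:ball}, we may assume that $|F_0(w_0)|\geq\delta$ at every center.

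Write $\DD(c,r)$ for the open disc with center $c$ and radius $r$. Since $|F_0|\leq d^2$ on $\DD(w_0,4/d)$, Jensen's formula shows that $F_0$ has $\nu\ll L^7$ zeros $\beta_1,\ldots,\beta_\nu$ in $\DD(w_0,2/d)$. Divide $F_0/d^2$ by their Blaschke product on this smaller disc. The quotient has no zeros, is bounded by $1$, and has modulus at least $\delta/d^2$ at $w_0$. Harnack's inequality gives
\[
 |F_0(w)|\geq\delta^4\prod_{i=1}^\nu|w-\beta_i|\qquad(|w-w_0|\leq1/d).
\]
Under the hypothesis of (3), the product is at most $e^{-\lambda/2}$. Hence $\nu\geq1$, and some factor is at most $e^{-\lambda/(2\nu)}\leq e^{-\lambda/L^8}$.
\end{proof}

We say that layers $0$ and $1$ are \emph{good} if they have these three properties. Put $K\coloneqq d/L^{25}$. Once layer $0$ is fixed, a \emph{type} consists of integers $1\leq\ell\leq k\leq K$ and directions $\alpha_1,\ldots,\alpha_\ell$, which need not be distinct. There are $d^{O(K)}$ types. A \emph{scale} is a power of two $H\geq L^{20}$. Given a type and a scale, set
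\begin{equation}\label{eq:theta}
 \theta\coloneqq\frac{k}{\ell L},\qquad
 \kappa\coloneqq\frac{\theta H}{4L^8}\geq\frac{L^{11}}4.
\end{equation}
A point $P\in\Zb^2$ \emph{has this type and scale} if $\deg P=k$, if $H\leq h(P)<2H$, and if there are distinct embeddings $\sigma_1,\ldots,\sigma_\ell\colon\Q(P)\to\C$ such that $\sigma_jP$ lies in the chart of $\alpha_j$ and satisfies
\begin{equation}\label{eq:type}
 |u|\leq e^{-\theta H},\qquad|w-\alpha_j|\leq e^{-2\kappa}.
\end{equation}
Write $\|(x,y)\|\coloneqq\max(1,|x|,|y|)$. For an integral point, $h(P)$ is the average of $\log\|\sigma P\|$ over all embeddings $\sigma$.

\begin{lemma}\label{lem:type}
Suppose that layers $0$ and $1$ of $f$ are good. Then every zero $P\in\Zb^2$ of $f$ with $\deg P\leq K$ and $h(P)\geq2L^{20}$ has some type and scale.
\end{lemma}
\begin{proof}
Put $k\coloneqq\deg P$, and choose the scale with $H\leq h(P)<2H$. Order the embeddings so that $a_j\coloneqq\log\|\sigma_jP\|$ is nonincreasing. Since $\sum_ja_j=kh(P)$ and $\sum_{j\leq k}1/j\leq L$, there is an $\ell$ with $\ell a_\ell\geq kh(P)/L$. For $j\leq\ell$, choose a chart in which $\sigma_jP$ has $|w|\leq1$. Then $|u|=e^{-a_j}\leq e^{-\theta H}$, and \eqref{eq:layers} gives $|F_0(w)|\leq e^{-\theta H/2}$. Now apply Lemma~\ref{lem:good}(3).
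\end{proof}

\section{Points of a prescribed type and scale}\label{sec:scale}

Throughout this section, fix good layers $0$ and $1$, a type, and a scale. Put $T\coloneqq\lfloor d/4\rfloor$. We bound the probability of a zero of this type and scale, uniformly in $H$. After some further layers have been fixed, a \emph{candidate} is a point of the given type and scale that is a zero of some member of $\mathcal B_d$ with those layers.

\subsection{An auxiliary curve}

The first $T$ layers determine the branches at infinity to high order. We construct a polynomial that is so small along these branches that its norm at every candidate must vanish.

\begin{lemma}\label{lem:curve}
Fix the layers $i<T$. There is a nonzero $G\in\Z[x,y]$ of degree at most $d$ that vanishes at every candidate.
\end{lemma}
\begin{proof}
For each $j\leq\ell$, work in the chart of $\alpha_j$ and put
\[
 z\coloneqq w-\alpha_j,\qquad\Phi(u,z)\coloneqq\sum_{i<T}u^iF_i(\alpha_j+z).
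\]
For $|u|\leq\delta^2$ and $|z|\leq\delta^4$, we have $|\partial_u\Phi-F_1(\alpha_j)|\leq\delta/2$ and $|\Phi(0,z)|<\delta^3/2$. By Rouch\'e's theorem, $\Phi(\cdot,z)$ has a unique zero $\varphi_j(z)$ of modulus less than $\delta^2$. This zero is holomorphic in $z$, and $|\Phi(u,z)|\geq\frac12\delta|u-\varphi_j(z)|$. If $P$ is a candidate, then $\Phi\ll de^{-T\theta H}$ at $\sigma_jP$. Hence this conjugate satisfies
\begin{equation}\label{eq:branch}
 |z|\leq\delta^4e^{-\kappa},\qquad|u-\varphi_j(z)|\leq e^{-T\kappa}.
\end{equation}

Put $n\coloneqq\lfloor d/L^{10}\rfloor$ and $a\coloneqq7T^2\ell\kappa/n^2$. Since $\ell\kappa=kH/(4L^9)$, we have $a\leq kHL^{11}\leq dH/L^{14}$. For a polynomial $G$ of degree at most $n$, write $G^*(u,w)\coloneqq u^nG$ in the relevant chart, and set
\[
 g_j(v)\coloneqq G^*\bigl(\varphi_j(\delta^4v),\alpha_j+\delta^4v\bigr).
\]
If the coefficients of $G$ have modulus at most $e^a$, then $|g_j|\leq d^2e^a$ on the unit disc. The same bound holds for the Taylor coefficients of $g_j$.

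There are at least $\exp(\frac72T^2\ell\kappa)$ choices of $G$ with integer coefficients in $[0,e^a]$. Record the real and imaginary parts of the first $T$ Taylor coefficients of $g_1,\ldots,g_\ell$ to within $e^{a-T\kappa}$. The number of possible records is at most
\[
 (3d^2e^{T\kappa})^{2T\ell}\leq\exp(3T^2\ell\kappa).
\]
Subtracting two polynomials with the same record gives a nonzero $G$, with coefficients of modulus at most $e^a$, for which these Taylor coefficients have modulus at most $2e^{a-T\kappa}$.

Let $P$ be a candidate. Every embedding satisfies $|G(\sigma P)|\leq d^4e^a\|\sigma P\|^n$. By \eqref{eq:branch}, this bound can be multiplied by $e^{-T\kappa}$ for $\sigma_1,\ldots,\sigma_\ell$. Therefore,
\[
 \frac1k\sum_\sigma\log|G(\sigma P)|\leq4L+a+2nH-\frac{TH}{4L^9}<0.
\]
Since $G(P)$ is an algebraic integer, it is zero.
\end{proof}

\subsection{Locating the intersections}

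We have no control over the singularities of the auxiliary curve. The next lemma gives a derivative bound that depends only on degrees.

\begin{lemma}\label{lem:bloch}
Let $\psi$ be holomorphic and nowhere zero on $\DD(c,\delta)$, and suppose that it takes each value at most $d$ times. Then $|\psi'(c)|\ll(d/\delta)|\psi(c)|$.
\end{lemma}
\begin{proof}
By Bloch's theorem, the image of $\log\psi$ contains a disc of radius $\gg\delta|\psi'(c)/\psi(c)|$. A disc of radius greater than $\pi d$ contains $d+1$ points with the same exponential.
\end{proof}

\begin{proposition}\label{prop:scale}
Given good layers $0$ and $1$, the conditional probability that $f$ has a zero of a prescribed type and scale is at most $2^{-d/5}$.
\end{proposition}
\begin{proof}
Reveal the layers $i<T$, and choose $G$ as in Lemma~\ref{lem:curve}. Let $\Gamma$ be the disjoint union of the smooth projective models of the distinct complex components of $G=0$. We omit the coordinate axes, which contain no candidate. Every conjugate of a candidate lifts to $\Gamma$.

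\emph{The layers $T\leq i<2T$.} Fix $j\leq\ell$, use the chart of $\alpha_j$, and put $z\coloneqq w-\alpha_j$. For $T\leq r<2T$, consider the meromorphic function
\[
 R_r\coloneqq-u^{-r}\sum_{i<r}u^iF_i(w)
\]
on $\Gamma$. It is a quotient of polynomials of degree at most $d$, so its degrees on the components sum to at most $d^2$. Let $V_r\subset\C$ consist of its values on components where it is constant, its finite critical values on the other components, and its finite values at the isolated zeros and poles of $u$ and $z$. The genera of the components sum to at most $d^2$, so the Riemann--Hurwitz formula gives $\#V_r\ll d^2$.

The set $V_r$ depends only on the layers $i<r$. Given those layers, Lemmas~\ref{lem:ball} and~\ref{lem:good}(2) show that $F_r(\alpha_j)$ is within $2\delta$ of $V_r$ with probability at most $1/2$. Outside an event of probability at most $\ell2^{-T}$, there is therefore, for every $j$, an index $r\in[T,2T)$ such that
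\[
 \DD(c,2\delta)\cap V_r=\varnothing,\qquad c\coloneqq F_r(\alpha_j).
\]
Assume this, and fix such an $r$ for each $j$. The inverse image of $\DD(c,2\delta)$ under $R_r$ is a disjoint union of at most $d^2$ \emph{sheets}, on each of which $t\coloneqq R_r$ is a holomorphic coordinate. On a sheet, each of $u(t)$ and $z(t)$ is holomorphic. Each is either constant, or nowhere zero and at most $d$-to-one. Lemma~\ref{lem:bloch} gives
\begin{equation}\label{eq:distortion}
 |u'|\ll(d/\delta)|u|,\qquad|z'|\ll(d/\delta)|z|\qquad\text{on }\DD(c,\delta).
\end{equation}

\emph{The layers $2T\leq i<3T$.} Fix these as well, and let $P$ be a remaining candidate. At a lift of $\sigma_jP$, equation \eqref{eq:layers} reads
\begin{equation}\label{eq:fixed}
 t=\sum_{i\geq r}u^{i-r}F_i(\alpha_j+z).
\end{equation}
By \eqref{eq:type}, we have $|t-c|\ll d^2e^{-2\kappa}$. Thus the lift lies on a sheet, with $t\in\DD(c,\delta^2)$. On that sheet, \eqref{eq:distortion} shows that $|u|,|z|\leq2e^{-2\kappa}$ and $|u'|,|z'|\leq e^{-\kappa}$ throughout $\DD(c,\delta^2)$. It follows that
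\[
 \Psi(t)\coloneqq\sum_{r\leq i<3T}u(t)^{i-r}F_i(\alpha_j+z(t))
\]
satisfies $|\Psi'|\leq1/2$ on this disc. The function $\Psi$ depends only on the sheet and the fixed layers. At the lift of $\sigma_jP$, equation \eqref{eq:fixed} gives $|t-\Psi(t)|\ll de^{-T\theta H}$. Hence two such lifts on the same sheet have $t$-coordinates differing by $O(de^{-T\theta H})$. Their values of $u$ and of $u/w$ then differ by at most $e^{-T\theta H/2}$. These two functions are $1/x$ and $1/y$, in some order.

Suppose that two candidates $P=(x,y)$ and $P'=(x',y')$ use the same sheet for every $j\leq\ell$. If $x$ and $x'$ are not conjugate, then
\[
 \frac{kTH}{2L}=\frac{\ell T\theta H}2
 \leq\sum_{\sigma,\sigma'}\log^+\left|\frac1{\sigma x}-\frac1{\sigma'x'}\right|^{-1}
 \leq k^2\bigl(h(x)+h(x')+\log2\bigr)\leq5k^2H.
\]
Here $\sigma$ and $\sigma'$ run over the embeddings of $\Q(P)$ and $\Q(P')$. The middle upper bound is Liouville's inequality, applied to each Galois orbit of pairs. The display contradicts $k\leq K$. Thus $x$ and $x'$ are conjugate, and so are $y$ and $y'$. At most $k^2d^{2\ell}$ candidates remain.

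\emph{The layers $i\geq3T$.} Each candidate has a conjugate with a coordinate of modulus at least $2$. That coordinate is not a root of any relation. Its powers with exponents at most $T$ correspond to monomials in the unrevealed layers. By \eqref{eq:free}, the candidate is a zero of $f$ with conditional probability at most $2^{-T}$. The total probability is at most
\[
 (\ell+k^2d^{2\ell})2^{-T}\leq2^{-d/5}.\qedhere
\]
\end{proof}

\section{The number of scales}\label{sec:roth}

Proposition~\ref{prop:scale} cannot be summed over infinitely many scales. We now show that few scales occur, even when all smooth curves with a given leading form are taken together.

The \emph{index} of a power series $\sum c_\nu z^\nu$ with respect to weights $r_1,\ldots,r_m$ is the least value of $\sum_i\nu_i/r_i$ with $c_\nu\ne0$. We use the following form of Roth's lemma \cite[Lemma~6.3.7]{BG}.

\begin{lemma}[Roth's lemma]\label{lem:roth}
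Let $B\in\Qb[x_1,\ldots,x_m]$ be nonzero, with partial degrees at most $d_1,\ldots,d_m\geq1$. Let $a\in\Qb^m$ and $0<\eta\leq1/2$. Suppose that $d_{i+1}\leq\eta d_i$ for $i<m$, and that
\[
 \min_id_ih(a_i)\geq\eta^{-1}\bigl(h(B)+4md_1\bigr).
\]
Then the index of $B$ at $a$ with respect to $d_1,\ldots,d_m$ is at most $2m\eta^{1/2^{m-1}}$.
\end{lemma}

We also need two classical facts about power series.

\begin{lemma}\label{lem:series}\leavevmode
\begin{enumerate}
\item Let $g\in\Z[X,Y]$ be monic in $Y$ up to sign, with discriminant $\Delta(X)$. Let $(a,b)\in\Zb^2$ be a zero of $g$ with $\Delta(a)\ne0$, and let $y(X)$ be the branch through it. Then the Taylor coefficients of $y(a+\Delta(a)^2t)$ are integers of $\Q(a,b)$.
\item Let $g$ be holomorphic and bounded by $S$ on the unit polydisc, with index at least $\lambda$ at the origin with respect to positive integers $r_i$. If $s>0$ and $|v_i|\leq e^{-s/r_i}$ for all $i$, then $|g(v)|\leq Se^{-\lambda s}$.
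\end{enumerate}
\end{lemma}
\begin{proof}
For (1), put $c\coloneqq\partial_Yg(a,b)$, which divides $\Delta(a)$. The polynomial $c^{-2}g(a+c^2t,b+cv)$ equals $v$ plus an integral combination of $t$ and monomials of degree at least two. It can therefore be solved recursively for $v$ as a power series in $t$ with integral coefficients. For (2), put $R\coloneqq\prod_ir_i$. Apply the Schwarz lemma to $\zeta\mapsto g\bigl((v_ie^{s/r_i}\zeta^{R/r_i})_i\bigr)$ at $\zeta=e^{-s/R}$.
\end{proof}

\begin{proposition}\label{prop:roth}
Fix layer $0$, with $F_0$ squarefree, and fix a type. There are at most $2^{2d/L}$ scales for which some smooth member of $\mathcal B_d$ with this layer has a zero of that type and scale.
\end{proposition}
\begin{proof}
Put
\[
 m\coloneqq2k\lceil L\rceil,\qquad n_0\coloneqq\ell\lceil L\rceil,\qquad
 C\coloneqq e^{d^2},\qquad\Omega\coloneqq\exp(2^{d/L}).
\]
Note that $m\leq d/L^{23}$. If the assertion fails, we can choose smooth polynomials $f_1,\ldots,f_m$ with the given layer $0$, and zeros $P_i=(a_i,b_i)$ of $f_i$ of the given type, whose heights $h_i$ satisfy $h_1\geq\Omega$ and $h_{i+1}\geq\Omega h_i$. Set $r_i\coloneqq\lfloor D/h_i\rfloor$, where $D$ is sufficiently large in terms of all these data.

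\emph{The branches.} Every complex zero of $f_i$ satisfies
\begin{equation}\label{eq:roots}
 |y|\leq(d+2)\max(1,|x|).
\end{equation}
Let $\Delta_i(x)$ be the discriminant of $f_i$ with respect to $y$. It has degree at most $d^2$, and the moduli of its coefficients sum to at most $d^{6d}$.

In this proof we use only the chart $(u,w)=(1/x,y/x)$. A direction in the other chart is replaced by its reciprocal, so all the $\alpha_j$ become roots of one polynomial $F_0$. The discriminant of $u^df_i$ with respect to $w$ satisfies the same coefficient bound as $\Delta_i$. Its constant term is the discriminant $\Delta_0$ of $F_0$, a nonzero integer, so it has no zero with $|u|\leq1/C$. On this disc the curve consists of $d$ holomorphic branches $w=\psi_{i,\alpha}(u)$. They are indexed by the roots $\alpha=\psi_{i,\alpha}(0)$ of $F_0$ and are bounded by $3$.

Distinct roots of $F_0$ are at distance at least $4^{-d^2}$, because $|\Delta_0|\geq1$. Also $|\psi_{i,\alpha}(u)-\alpha|\leq6C|u|$. Since $h_i\geq\Omega$, it follows from \eqref{eq:type} that the $j$th distinguished conjugate of $P_i$ lies on the branch $\psi_{i,\alpha_j}$. In particular, $\Delta_i(a_i)\ne0$.

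\emph{The auxiliary polynomial.} We seek $A\in\Z[x_1,y_1,\ldots,x_m,y_m]$, of degree less than $d$ in $y_i$ and of total degree at most $r_i$ in $(x_i,y_i)$. Each pair of variables contributes at least $dr_i/2$ monomials. For each $I\subset\{1,\ldots,m\}$ with $|I|\geq n_0$ and each map $j\colon I\to\{1,\ldots,\ell\}$, substitute
\[
 (x_i,y_i)=\bigl(1/u_i,\ \psi_{i,\alpha_{j(i)}}(u_i)/u_i\bigr)\qquad(i\in I).
\]
Then $A\prod_{i\in I}u_i^{r_i}$ becomes a power series in the $u_i$, whose coefficients are polynomials in the other variables. We require its index with respect to $(r_i)_{i\in I}$ to be at least $L^2|I|$.

These are linear conditions over $E\coloneqq\Q(\alpha_1,\ldots,\alpha_\ell)$, a field of degree at most $d^\ell$. When $|I|=n$, the number of exponents $\nu$ with $\sum_{i\in I}\nu_i/r_i<L^2n$ is asymptotic to $(L^2n)^n\prod_{i\in I}r_i/n!$ as $D\to\infty$. It is therefore at most $(eL^2)^n\prod_{i\in I}r_i$. The number of conditions divided by the number of unknowns is at most
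\[
 \sum_{n\geq n_0}\binom mn\ell^n\left(\frac{2eL^2}d\right)^n
 \leq\sum_{n\geq n_0}\left(\frac{4e^2kL^2}d\right)^n
 \leq10^{-n_0}\leq\frac1{2d^\ell}.
\]
By Lemma~\ref{lem:series}(1), multiplying the condition indexed by $\nu$ by $\Delta_0^{2|\nu|}$ makes its coefficients integral. By Cauchy's estimate, all their conjugates then have modulus at most $3^{r_1+\cdots+r_m}C^{3|\nu|}$, where $|\nu|\leq L^2mr_1\leq dr_1$. Expanding in an integral basis of $E$ gives at most half as many equations over $\Z$ as unknowns. Siegel's lemma supplies a nonzero solution whose coefficients have modulus at most $\exp(d^4r_1)$.

\emph{A nonzero Taylor coefficient.} Since the $f_i$ are absolutely irreducible, the coordinate ring of the product of the curves is a domain. It is free over $\C[x_1,\ldots,x_m]$, with basis the monomials of degree less than $d$ in each $y_i$. Thus $A$ has nonzero norm $B\in\Z[x_1,\ldots,x_m]$. This norm is the product of the values of $A$ over the $d^m$ choices of roots $y_i$ of $f_i(x_i,y_i)$. By \eqref{eq:roots}, it satisfies
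\[
 \deg_{x_i}B\leq d^mr_i,\qquad h(B)\leq2d^{m+4}r_1.
\]
Equation \eqref{eq:roots} also gives $h(a_i)\geq h_i/2$, so $r_ih(a_i)\geq D/4$. Since $r_1\leq D/\Omega$, Lemma~\ref{lem:roth} applies with $d_i=d^mr_i$ and $\eta=\Omega^{-1/2}$. The index of $B$ at $(a_1,\ldots,a_m)$ with respect to the $r_i$ is consequently at most
\[
 2md^m\Omega^{-1/2^m}\leq d^{-4}.
\]
Every factor of the norm is holomorphic at this point, because $\Delta_i(a_i)\ne0$. Expand $A$ in powers of the $x_i-a_i$ along the branches through the $P_i$. This expansion must have a nonzero coefficient whose exponent $\nu$ satisfies
\begin{equation}\label{eq:index}
 \sum_i\nu_i/r_i\leq d^{-4}.
\end{equation}
Let $\omega$ be this coefficient multiplied by $\prod_i\Delta_i(a_i)^{2\nu_i}$. By Lemma~\ref{lem:series}(1), it is a nonzero integer of $\Q(P_1,\ldots,P_m)$.

\emph{The norm of $\omega$.} Let $\tau$ be a complex embedding of this field. Put $X_i\coloneqq\|\tau P_i\|$ and $Y_i\coloneqq CX_i^{d^2}$. On $|x-\tau a_i|\leq1$, both $|\Delta_i|$ and $|\Delta_i'|$ are at most $Y_i/2$. Hence $\Delta_i$ has no zero in the closed disc about $\tau a_i$ of radius $|\Delta_i(\tau a_i)|/Y_i\leq1/2$. The branch through $\tau P_i$ is holomorphic there. Cauchy's estimate gives
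\begin{equation}\label{eq:cauchy}
 |\tau\omega|\leq S_\tau\prod_iY_i^{2\nu_i},
\end{equation}
where $S_\tau$ is the maximum of $|A|$ along these branches over the product of the discs.

Let $I_\tau$ be the set of $i$ for which $\tau$ restricts to one of the $\ell$ distinguished embeddings of $\Q(P_i)$. For $i\in I_\tau$, we have $\log X_i\geq\theta h_i/2$ and $|\tau a_i|\geq X_i/3$. Throughout the $i$th disc, it follows that
\[
 C|u_i|\leq4C/X_i\leq e^{-\theta D/(4r_i)}.
\]
If $|I_\tau|\geq n_0$, apply Lemma~\ref{lem:series}(2), in the variables $Cu_i$, to the power series attached to $I_\tau$. Together with \eqref{eq:roots}, this gives
\begin{equation}\label{eq:sup}
 \log S_\tau\leq2d^4r_1+\sum_ir_i\log X_i-\tfrac14\theta DL^2\bigl(|I_\tau|-n_0\bigr).
\end{equation}
If $|I_\tau|<n_0$, the same inequality follows from the triangle inequality.

Now average over $\tau$. The average of $\log X_i$ is $h_i$, and the average of $|I_\tau|$ is $m\ell/k=2n_0$. Neither statement requires the fields $\Q(P_i)$ to be linearly disjoint. The average of $\log|\tau\omega|$ is nonnegative. Since $\theta n_0=m/(2L)$, equations \eqref{eq:index}--\eqref{eq:sup} imply
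\[
 0\leq\frac{2d^4D}\Omega+mD-\frac{mDL}8+\frac{4D}{d^2}.
\]
This is false for large $d$.
\end{proof}

\section{Points over finite fields}\label{sec:local}

Say that $f$ \emph{fails at $p$} if its reduction has no zero in $\F_p^2$ with nonzero gradient. If $f$ does not fail at $p$, then Hensel's lemma gives a zero in $\Z_p^2$. We first use smoothness to exclude all large primes simultaneously.

\begin{lemma}\label{lem:large}
A smooth $f\in\mathcal B_d$ does not fail at any prime $p>d^{54}$.
\end{lemma}
\begin{proof}
Let $\mathcal F$ be the homogenization of $f$, and let $S_n$ denote the ternary forms of degree $n$. The three partial derivatives of $\mathcal F$ form a regular sequence over $\Q$, so the map $S_{2d+1}^3\to S_{3d}$ that they define is surjective over $\Q$. Its matrix has at most $5d^2$ rows, and its columns have length at most $d^2$. Thus some maximal minor is a nonzero integer of modulus at most $d^{10d^2}$.

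Suppose that every irreducible factor of $\mathcal F$ over $\overline{\F}_p$ has degree at most $d/2$. Grouping factors, we can write $\mathcal F=AB$ over this field with $\deg A,\deg B\geq d/4$. The image of our map lies in the ideal $(A,B)$. The syzygies that are multiples of $(B,-A)$ show that this ideal has codimension at least $\deg A\deg B\geq3d^2/16$ in $S_{3d}$. The minor then has $p$-adic valuation at least $3d^2/16$, which is impossible for $p>d^{54}$.

Hence there is an irreducible factor of degree greater than $d/2$. It is unique and simple, so it is defined over $\F_p$. By Weil's bound, its normalization has at least $p+1-d^2\sqrt p$ rational points. Only $O(d^2)$ of them lie over the line at infinity or over singular points of $\mathcal F=0$.
\end{proof}

For the other odd primes we use a fourth moment. The Fourier estimate in the proof follows a method of Konyagin \cite{Kon92} (compare \cite{BV}).

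\begin{lemma}\label{lem:medium}
For every odd prime $p\leq d^{54}$, the probability that $f$ fails at $p$ is $O(p^{-2})$.
\end{lemma}
\begin{proof}
Put $n\coloneqq\lceil L^2\rceil$. If $p\leq d^{1/4}$, let $\mathcal A\coloneqq\F_p^\times$. Otherwise, let $\mathcal A$ consist of the elements of order greater than $2n^2$. In both cases $\#\mathcal A\geq p/2$. Let $a_1,\ldots,a_r\in\mathcal A$ be distinct, with $r\leq4$, and let $g$ be a random sign polynomial of degree at least $d/2$. We claim that $(g(a_1),\ldots,g(a_r))$ is within $\exp(-d^{1/3})$ of uniform in total variation.

For nonzero $\xi\in\F_p^r$, let $s_i$ be the residue of $2\sum_t\xi_ta_t^i$ of least absolute value. The Fourier coefficient at $\xi$ has modulus
\[
 \prod_i|\cos(\pi s_i/p)|\leq\exp\Bigl(-\sum_is_i^2/p^2\Bigr).
\]
It suffices to show that the last sum is at least $d^{2/5}$. By the Vandermonde determinant, no four consecutive $s_i$ vanish. This settles the case $p\leq d^{1/4}$. For larger $p$, it is enough that any $2n^3$ consecutive terms include one with $|s_i|\geq p/n$.

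Suppose that the block beginning at $i_0$ contains no such term. Define a $\Q$-linear functional $\Lambda$ on polynomials of degree less than $2n^3$ by $\Lambda(X^i)\coloneqq s_{i_0+i}$. Since $2^n>p^4$, the pigeonhole principle gives relations $q_1,q_2$ of degree less than $n$ such that $q_1(X)$ and $q_2(X^{n^2})$ vanish at every $a_t$. We may assume that $q_1(0)\ne0$. On a monomial multiple of either polynomial, $\Lambda$ takes a value that is divisible by $p$ and smaller than $p$ in modulus. That value is zero.

Let $q\in\Z[X]$ be the monic greatest common divisor of $q_1(X)$ and $q_2(X^{n^2})$ over $\Q$. B\'ezout's identity gives $\Lambda(X^jq)=0$ for $0\leq j\leq3$. Reducing modulo $p$, we find that $q(a_t)=0$ for some $t$. By Lemma~\ref{lem:dilation}(1), the polynomial $q$ is a product of cyclotomic polynomials of degree less than $n$. Thus $a_t$ has order at most $2n^2$. This contradiction proves the claim.

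Apply the claim to the coefficients of $1,y,\ldots,y^7$ in $f$, which are independent sign polynomials in $x$. By Hermite interpolation in $y$, the values of $(f,\partial_yf)$ at up to four distinct points of $\mathcal A\times\F_p$ are jointly within $8\exp(-d^{1/3})$ of uniform. Let $N$ count the points of $\mathcal A\times\F_p$ with $f=0$ and $\partial_yf\ne0$, and put $\mu\coloneqq(1-1/p)\#\mathcal A$. Comparison with a binomial variable gives
\[
 \mathbf E(N-\mu)^4\ll p^2+p^8\exp(-d^{1/3})\ll p^2.
\]
Since $\mu\geq p/3$, Markov's inequality gives $\Prob(N=0)\ll p^{-2}$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Insolubility}
We first sum the inverse theorem over the possible sizes of $\rho(P)$. We then sum the estimate for large points over types and scales.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
By \eqref{eq:smooth} and Lemma~\ref{lem:torsion}, it suffices to sum $\rho(P)$ over the points $P\in\mathcal P$ with $(\deg P)^2h(P)\leq d^2/L^{16}$. Put $R\coloneqq\lfloor d^2/L^{15}\rfloor$. Group the points with $\rho(P)>2^{-R}$ according to the integer $r$ for which $2^{-r}<\rho(P)\leq2^{1-r}$. By \eqref{eq:rho} and Proposition~\ref{prop:inverse}, they contribute at most
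\[
 \sum_{r\geq d/(2L^5)}2^{1-r/2}\ll2^{-d/(4L^5)}.
\]
Lemma~\ref{lem:count}, applied to both coordinates for each value of $\deg P$, shows that there are at most $\exp(O(d^2/L^{16}))$ points in all. Those with $\rho(P)\leq2^{-R}$ therefore contribute at most $2^{-R/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Points with $\deg P\leq K$ and $h(P)<2L^{20}$ are covered by Theorem~\ref{thm:small}. By \eqref{eq:smooth} and Lemmas~\ref{lem:good} and~\ref{lem:type}, it remains to bound the probability that $f$ is smooth, has good layers $0$ and $1$, and has a zero of some type and scale.

Condition on good layers $0$ and $1$. There are $d^{O(K)}$ types. For each type, Proposition~\ref{prop:roth} gives a list of at most $2^{2d/L}$ possible scales. This list depends only on layer $0$, so Proposition~\ref{prop:scale} applies to each of its members. The conditional probability is at most
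\[
 d^{O(K)}\,2^{2d/L}\,2^{-d/5}\leq2^{-d/6}.\qedhere
\]
\end{proof}

\subsection{Local solubility}
The estimates of Section~\ref{sec:local} reduce the problem to a fixed finite set of primes.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $d$ be odd. Then $f(x,0)$ has a real root. Also $f(1,0)\equiv d+1\equiv0$ and $\partial_yf(1,0)\equiv d\equiv1$ modulo $2$, so $f$ does not fail at $2$.

Fix $N\geq3$, and consider the finite quotient ring
\[
 \mathcal R\coloneqq\prod_{3\leq p\leq N}\ \prod_{(a,b)\in\F_p^2\setminus\{(0,0)\}}
 \F_p[x,y]/(x-a,y-b)^2
\]
of $\Z[x,y]$. The ideal $(x,y)$ is the unit ideal in $\mathcal R$. For every $j$, the monomials of degree at least $j$ therefore generate $\mathcal R$ additively. Since $\mathcal R$ has odd order, each nontrivial additive character takes a value other than $\pm1$ on infinitely many monomials. Its expected value at $f$ thus tends to zero, and $f$ becomes equidistributed in $\mathcal R$.

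In the limit, each point $(a,b)\ne(0,0)$ modulo $p$ is a zero with nonzero gradient with probability $p^{-1}-p^{-3}$, and these events are independent. Hence the lower limit of the probability that $f$ fails at no prime $p\leq N$ is at least the product in the theorem, restricted to $p\leq N$. By \eqref{eq:smooth} and Lemmas~\ref{lem:large} and~\ref{lem:medium}, the probability of failure at a larger prime is $O(1/N+d^{-1/2})$. Now let $N\to\infty$.

Finally, the quantities $(1-p^{-1}+p^{-3})^{p^2-1}$ for $p=3,5,7$ are less than $0.0602$, $0.0061$, and $0.0008$. Their sum over $p\geq11$ is less than $0.0001$. The product therefore exceeds $0.93$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB}
S.~Akhtari and M.~Bhargava,
\emph{A positive proportion of Thue equations fail the integral Hasse principle},
American Journal of Mathematics \textbf{141} (2019), 283--307.

\bibitem{BKK}
L.~Bary-Soroker, D.~Koukoulopoulos, and G.~Kozma,
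\emph{Irreducibility of random polynomials: general measures},
Inventiones Mathematicae \textbf{233} (2023), 1041--1120.

\bibitem{BeS}
F.~Beukers and C.~J.~Smyth,
\emph{Cyclotomic points on curves},
Number Theory for the Millennium, I, A~K~Peters, 2002, 67--85.

\bibitem{Bha}
M.~Bhargava,
\emph{Most hyperelliptic curves over $\Q$ have no rational points},
preprint (2013), arXiv:1308.0395.

\bibitem{Bom}
E.~Bombieri,
\emph{The Mordell conjecture revisited},
Annali della Scuola Normale Superiore di Pisa (4) \textbf{17} (1990), 615--640.

\bibitem{BG}
E.~Bombieri and W.~Gubler,
\emph{Heights in Diophantine Geometry},
Cambridge University Press, 2006.

\bibitem{BV}
E.~Breuillard and P.~P.~Varj\'u,
\emph{Irreducibility of random polynomials of large degree},
Acta Mathematica \textbf{223} (2019), 195--249.

\bibitem{BS}
T.~Browning and W.~Sawin,
\emph{Random Diophantine equations of large degree},
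preprint (2025), arXiv:2510.26191.

\bibitem{CZ}
P.~Corvaja and U.~Zannier,
\emph{A subspace theorem approach to integral points on curves},
Comptes Rendus Math\'ematique \textbf{334} (2002), 267--271.

\bibitem{Dob}
E.~Dobrowolski,
\emph{On a question of Lehmer and the number of irreducible factors of a polynomial},
Acta Arithmetica \textbf{34} (1979), 391--401.

\bibitem{DK}
A.~Dubickas and S.~V.~Konyagin,
\emph{On the number of polynomials of bounded measure},
Acta Arithmetica \textbf{86} (1998), 325--342.

\bibitem{Kog}
C.~Kogler,
\emph{The Odlyzko--Poonen conjecture on irreducibility of random polynomials},
preprint (2026), arXiv:2609.26771.

\bibitem{Kon92}
S.~V.~Konyagin,
\emph{Estimates for Gaussian sums and Waring's problem modulo a prime},
Trudy Matematicheskogo Instituta imeni V.~A.~Steklova \textbf{198} (1992), 111--124.

\bibitem{Kon99}
S.~V.~Konyagin,
\emph{On the number of irreducible polynomials with $0,1$ coefficients},
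Acta Arithmetica \textbf{88} (1999), 333--350.

\bibitem{Lev}
A.~Levin,
\emph{Integral points of bounded degree on affine curves},
Compositio Mathematica \textbf{152} (2016), 754--768.

\bibitem{OS}
K.~Ono and A.~A.~Swaminathan,
\emph{On a conjecture of Browning and Sawin on random hypersurfaces with sign coefficients},
preprint (2026), arXiv:2609.18879.

\bibitem{PV}
B.~Poonen and J.~F.~Voloch,
\emph{Random Diophantine equations},
Arithmetic of Higher-Dimensional Algebraic Varieties, Progress in Mathematics, vol.~226, Birkh\"auser, 2004, 175--184.

\bibitem{Voj92}
P.~Vojta,
\emph{A generalization of theorems of Faltings and Thue--Siegel--Roth--Wirsing},
Journal of the American Mathematical Society \textbf{5} (1992), 763--804.

\bibitem{Voj96}
P.~Vojta,
\emph{Roth's theorem with moving targets},
International Mathematics Research Notices \textbf{1996} (1996), 109--114.

\bibitem{Wir}
E.~Wirsing,
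\emph{On approximations of algebraic numbers by algebraic numbers of bounded degree},
Proceedings of Symposia in Pure Mathematics, vol.~20, American Mathematical Society, 1971, 213--247.

\bibitem{Cub}
\emph{An explicit conditional height bound for perfect cuboids},
preprint (2026), arXiv:2612.17510.

\end{thebibliography}
\end{document}
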